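# The Runge–Gross theorem for atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Runge–Gross theorem states that, for a fixed initial state, the time-dependent one-particle density determines the external potential up to a function of time. It is the foundation of time-dependent density functional theory, but existing proofs exclude point nuclei. We prove it for $N$ electrons in $\mathbb R^3$ with Coulomb interaction and fixed or moving point nuclei. We also remove the time-analyticity assumption for nuclear paths and uniform fields, and for arbitrary external charges in a bounded region where the density is positive.

## 1. The problem and previous results

Runge and Gross [RG] assumed that the potentials are analytic in time, and compared time derivatives of the density of every order. For Coulomb systems the wave function in general has only finitely many time derivatives [YMB, FLLS]. The best rigorous results are the following.

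* Fournais, Lampart, Lewin and Sørensen [FLLS] proved the theorem in $\mathbb R^3$ when the potentials, the interaction and the initial state are smooth, the difference of the potentials is analytic in time, and the initial density is positive almost everywhere. For the Coulomb interaction they could identify only finitely many Taylor coefficients. They left uniqueness open, calling it "a fundamental problem for Coulomb potentials as in atoms and molecules".
* Lauritsen, Lewin and Oldenburg proved short-time existence and uniqueness of the potential on the torus, with Coulomb interaction and without time-analyticity. The density must be bounded below by a positive constant. The data are analytic in space in [LLO1]. In [LLO2] the potential lies in $H^2$ and the density in $H^4$. Both papers explicitly exclude point nuclei. The first lists them as an important open problem, and uses the torus to avoid the decay of the density at infinity.
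* If two potentials differ only by a uniform field, uniqueness follows from Ehrenfest's theorem; see [RPB].

We treat point nuclei, the whole space, and densities with zeros.

## 2. Results

Let $N\ge1$ and $\lambda\in\mathbb R$. Let $\mathcal H$ be the antisymmetric subspace of $L^2((\mathbb R^3\times\{\uparrow,\downarrow\})^N)$. For a function $f$ on $\mathbb R^3$ put $\hat f=\sum_jf(x_j)$. We consider
$$
i\partial_t\Psi=H_v(t)\Psi,\qquad H_v(t)=-\Delta+\widehat{v(t)}+\lambda\sum_{j<k}|x_j-x_k|^{-1}.
$$
We regard $\Psi$ as a function of $x=x_1$ with values in the $L^2$ space $\mathfrak h$ of all remaining variables, including the spins. The density is $\rho(t,x)=N\|\Psi(t,x)\|_{\mathfrak h}^2$.

A real potential is **admissible** on $[0,T)$ if
$$
v(t,x)=-\sum_{m=1}^M\frac{Z_m}{|x-R_m(t)|}+E(t)\cdot x+u(t,x),
$$
where $M\ge0$, $Z_m\ne0$, the functions $R_m$ and $E$ are $C^1$, the points $R_m(t)$ are distinct at each time, and
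$$
u\in C([0,T);L^2+L^\infty)\cap C^1([0,T);L^{3/2}+L^\infty).
$$

Write $\mathbf x=(x_1,\dots,x_N)$ and
$$
\Sigma=\{\Psi\in\mathcal H:\ \mathbf x^\alpha\partial^\beta\Psi\in L^2\text{ for }|\alpha|+|\beta|\le2\}.
$$
We use Yajima's existence theorem [Y, Theorems 1.4 and 1.8, with $p_D=2$]. It allows a uniform $C^1$ field, together with one- and two-body potentials in $C_tL^2+C_tL^\infty$ whose time derivatives lie, locally in time, in $L^{8/5}_tL^{4/3}+L^1_tL^\infty$. Admissible potentials qualify. The theorem gives a unitary propagator, and data in $\Sigma$ at any initial time give a unique solution
$$
\Psi\in C([0,T);\Sigma)\cap C^1([0,T);\mathcal H).
$$
In particular $\rho$ is continuous.

**Theorem 1.** Let $v_1,v_2$ be admissible, each with its own nuclei, field $E_j$ and remainder $u_j$. Suppose they produce the same density $\rho$ on $[0,T)\times\mathbb R^3$ from the same initial state $\Psi_0\in\Sigma\setminus\{0\}$. Suppose that $u_2-u_1=a+b$, where:

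**(A)** Either $a=0$, or the following hold: $\rho(0,\cdot)>0$ almost everywhere, $a:[0,T)\to L^2+L^\infty$ is real-analytic, and its Taylor coefficients at $0$ satisfy $a_k\in W^{1,1}_{\rm loc}$ and $a_0\in L^3_{\rm loc}$.

**(B)** There is a compact set $K$, possibly empty, such that every $b(t)$ is harmonic in $\mathbb R^3\setminus K$ and $\rho>0$ on $[0,T)\times K$.

Then $v_2(t,x)-v_1(t,x)=c(t)$ on $[0,T)\times\mathbb R^3$.

The theorem has three main special cases.

1. **The original Runge–Gross statement for Coulomb systems** ($b=0$, $K=\emptyset$). The initial state may be any molecular eigenstate below the essential spectrum. Such a state decays exponentially, so it lies in $\Sigma$. It is real-analytic on the connected, full-measure set where no particles meet, so its density is positive almost everywhere.
2. **Moving nuclei in a laser field** ($u_1=u_2$, $K=\emptyset$). For *every* nonzero $\Psi_0\in\Sigma$, the density determines the number, charges and paths of the nuclei, and the field. No analyticity or positivity is assumed.
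3. **External charges in a bounded region** ($a=0$). Inside $K$ the difference of the potentials is arbitrary and may be singular. No analyticity is assumed in time or in space.

The positivity in (B) holds for a short time if it holds at $t=0$. Generically it holds for all time.

**Proposition 2.** Let $N\ge2$ and let $v$ be admissible. The states $\Psi_0$ for which $\rho>0$ everywhere on $[0,T)\times\mathbb R^3$ form a dense $G_\delta$ subset of $\Sigma$.

On the torus, the setting of [LLO1, LLO2], we need no structural condition on $v_2-v_1$.

**Theorem 3.** Work on $\mathbb T^3$ with the periodic Coulomb interaction. Let $v_1(t)=v_0+u(t)$, where $v_0\in L^2$ (for example, point nuclei) and $u\in C^2([0,T);L^3)$. Let $\Psi_0\in H^2$ satisfy $H_{v_1}(0)\Psi_0\in H^1$, as every eigenstate does. Suppose the resulting density is positive on $[0,T)\times\mathbb T^3$. If $v_2\in C([0,T);L^2)$ has a solution in $C_tH^2\cap C^1_tL^2$ with the same initial state and density, then $v_2-v_1=c(t)$.

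These are uniqueness theorems. We do not construct a potential for a prescribed density. In $\mathbb R^3$ we do not treat differences whose charges are both non-analytic in time and spread out to infinity.

**Method.** We adapt the uniqueness scheme for Kohn–Sham equations coupled to classical nuclei in Baumeier et al. [B+], which builds on Cancès and Le Bris [CL]. That scheme takes $H^2$ solutions from Yajima's theory and compares them in a weaker norm. Displacing a nucleus is a Lipschitz perturbation in $L^{3/2,\infty}$, and dispersion in Lorentz spaces controls this perturbation. Newton's law then closes a Grönwall inequality.

Here the potential obeys no equation of motion, and we show that equality of the densities can replace Newton's law. This uses van Leeuwen's force-balance equation [vL], whose double-divergence structure is also central to [LLO1], together with a Liouville theorem for $\operatorname{div}(\rho\nabla\,\cdot\,)$ that allows $\rho$ to vanish. We compare solutions in the energy norm, as in [LLO2] and in weak–strong uniqueness for Schrödinger maps [JS]. The wave function is differentiated only once in time.

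## 3. Preliminaries

Inner products are antilinear in the first argument. Constants may depend on the solutions and on a compact time interval. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

For $\Phi\in\mathcal H$ put $\sigma_k[\Phi](x)=\sqrt N\|\nabla_1^k\Phi(x)\|_{\mathfrak h}$. Since $|\nabla\sigma_k|\le\sigma_{k+1}$, the Sobolev embedding $H^1\subset L^{6,2}\subset L^6$ gives
$$
\|\sigma_k[\Phi]\|_{L^{6,2}}\le C\|\Phi\|_{H^{k+1}}.
$$
For $\Phi\in H^2$, the density $\rho=\sigma_0^2$ satisfies
$$
|\nabla\rho|\le2\sigma_0\sigma_1,\qquad |\nabla^2\rho|\le C(\sigma_0\sigma_2+\sigma_1^2).\tag{1}
$$
It lies in $H^2\cap W^{1,6}$, is continuous, and tends to zero at infinity. The map $\Phi\mapsto\rho$ is continuous from $H^2$ to $W^{1,6}$.

If $\rho(R)=0$, apply the one-dimensional Hardy inequality along rays from $R$, and then the three-dimensional one. This gives
$$
\int\frac{\rho}{|x-R|^4}\le4\int\frac{\sigma_1^2}{|x-R|^2}\le16\int\sigma_2^2<\infty.\tag{2}
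$$

We measure potentials in the real Banach spaces
$$
X=L^{3/2,\infty}+L^\infty,\qquad Y=\{f+e\cdot x:f\in X,\ e\in\mathbb R^3\},
$$
with $\|f+e\cdot x\|_Y=\|f\|_X+|e|$. We have $L^2+L^\infty\subset X\subset L^{4/3}+L^\infty$.

Set $\|\Phi\|_*=\|\Phi\|+\|\sigma_0[\Phi]\|_{L^{6,2}}$, so that $\|\Phi\|_*\le C\|\Phi\|_{H^1}$. Hölder's inequality in Lorentz spaces gives
$$
|\langle\Phi,\hat f\Phi'\rangle|\le C\|f\|_X\|\Phi\|_*\|\Phi'\|_*.\tag{3}
$$
As in [CL, B+], it also gives
$$
\Big\|\frac1{|x-R|}-\frac1{|x-R'|}\Big\|_{L^{3/2,\infty}}
\le\Big\|\frac{|R-R'|}{|x-R||x-R'|}\Big\|_{L^{3/2,\infty}}\le C|R-R'|.\tag{4}
$$
Thus an admissible potential is locally Lipschitz in time with values in $Y$.

**Lemma 4 (dispersion).** For admissible $v$ and $\Psi_0\in\Sigma$, the function $t\mapsto\|\partial_t\Psi(t)\|_*$ lies in $L^2_{\rm loc}([0,T))$.

*Proof.* Let $y$ run over the variables $x_j$ and $(x_j-x_k)/\sqrt2$. Write $L^p_y$ for $L^p$ in $y\in\mathbb R^3$ with values in $L^2$ of the orthogonal variables and spins. For a time interval $J$ put
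$$
\mathcal S(J)=L^\infty(J;L^2)\cap L^2(J;L^{6,2}_{x_1})\cap\bigcap_yL^{8/3}(J;L^4_y).
$$
The Strichartz estimates in $\mathbb R^3$ [KT, Theorems 1.2 and 10.1] state that
$$
\|e^{it\Delta}f\|_{L^{8/3}_tL^4}+\|e^{it\Delta}f\|_{L^2_tL^{6,2}}\le C\|f\|_2.
$$
They extend to Hilbert-valued $f$: expand $f$ in an orthonormal basis and apply the triangle inequality to $\sum_n|e^{it\Delta}f_n|^2$ in $L^{4/3}_tL^2$ and in $L^1_tL^{3,1}$.

The propagator of $H_0(t)=-\Delta+\widehat{E(t)\cdot x}$ is $e^{it\Delta}$ followed by a translation and by multiplication with a function of modulus one. It therefore maps $L^2$ boundedly into $\mathcal S(J)$.

The Christ–Kiselev lemma [CK] says that an integral operator bounded from $L^p_t$ to $L^q_t$, with $p<q$, stays bounded when truncated to $s<t$. Since $8/5<2$, duality and Duhamel's formula give
$$
\|\Phi\|_{\mathcal S(J)}\le C\Big(\|\Phi(\inf J)\|+\|F_0\|_{L^1_tL^2}+\sum_y\|F_y\|_{L^{8/5}_tL^{4/3}_y}\Big)\tag{5}
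$$
whenever $i\partial_t\Phi=H_0\Phi+F_0+\sum_yF_y$ on $J$.

Write $D_hf(t)=(f(t+h)-f(t))/h$ for small $h>0$, and take $\Phi=D_h\Psi$. It is continuous in $H^2$, so its $\mathcal S(J)$ norm is finite. It is bounded in $L^2$ uniformly in $h$, and it solves
$$
i\partial_t\Phi=H_v(t)\Phi+\widehat{D_hv}\,\Psi(t+h).
$$
Each term of $H_v-H_0$ is a function of one variable $y$, bounded in $L^2+L^\infty$. These terms contribute at most $C(|J|^{1/4}+|J|)\|\Phi\|_{\mathcal S(J)}$ to (5). We absorb this contribution by taking $J$ short.

By (4), $D_hv$ is bounded in $Y\subset L^{4/3}+\langle x\rangle L^\infty$. Also $\Psi$ is bounded in each $L^\infty_{x_j}$, and $\langle\mathbf x\rangle\Psi$ is bounded in $L^2$. So the last term contributes a bounded amount.

Hence $D_h\Psi$ is bounded in $\mathcal S$ on compact intervals, uniformly in $h$. As $h\to0$, $D_h\Psi(t)\to\partial_t\Psi(t)$ in $L^2$, and Fatou's lemma finishes the proof. ∎

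## 4. Two consequences of equal densities

Let $\Psi_1,\Psi_2$ be the solutions in Theorem 1, and put
$$
w=v_2-v_1,\qquad\phi=\Psi_2-\Psi_1.
$$
Subtracting a function of time from $u_2$ and $b$ changes only the phase of $\Psi_2$. We may therefore assume
$$
\int_{|x|<1}w(t,x)\,dx=0,\tag{6}
$$
and we must show that $w=0$.

**Lemma 5 (the potential controls the state).** On each compact interval $I\subset[0,T)$ there are $\kappa\in L^2(I)$ and a Lipschitz function $\mathcal E$, comparable to $\|\phi\|_{H^1}^2$, such that
$$
\mathcal E'\le C\mathcal E+\kappa\,\|w\|_Y\,\mathcal E^{1/2}\quad\text{a.e. on }I.
$$

*Proof.* Let $L(t)=\widehat{E_1(t)\cdot x}$ and $A(t)=H_{v_1}(t)-L(t)+C_0$. For large $C_0$, the quantity $\mathcal E=\langle\phi,A\phi\rangle$ is comparable to $\|\phi\|_{H^1}^2$. We have
$$
\mathcal E(s)-\mathcal E(t)=\langle\phi(s),(A(s)-A(t))\phi(s)\rangle+\operatorname{Re}\langle A(t)(\phi(s)+\phi(t)),\phi(s)-\phi(t)\rangle.
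$$
By (3) and (4), the first term is bounded in modulus by $C|s-t|\,\mathcal E(s)$. So $\mathcal E$ is Lipschitz. Since $i\partial_t\phi=(A+L-C_0)\phi+\hat w\Psi_2$, we get
$$
\mathcal E'\le C\mathcal E+2\operatorname{Im}\langle A\phi,L\phi\rangle+2\operatorname{Im}\langle A\phi,\hat w\Psi_2\rangle.
$$
The middle term equals $2\operatorname{Im}\langle\nabla\phi,(\nabla L)\phi\rangle$, which is at most $C\mathcal E$.

The last term contains two derivatives of $\phi$, and equality of the densities removes them. Since $H_{v_j}-A$ is multiplication by a real function,
$$
\int w\,\partial_t\rho=2\operatorname{Re}\langle\partial_t\Psi_j,\hat w\Psi_j\rangle=-2\operatorname{Im}\langle A\Psi_j,\hat w\Psi_j\rangle,\qquad j=1,2.
$$
All terms are defined, because $\hat w\Psi_j\in L^2$. The left side does not depend on $j$. Therefore
$$
\operatorname{Im}\langle A\phi,\hat w\Psi_2\rangle
=\operatorname{Im}\langle A\Psi_1,\hat w\Psi_1\rangle-\operatorname{Im}\langle A\Psi_1,\hat w\Psi_2\rangle
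=-\operatorname{Im}\langle A\Psi_1,\hat w\phi\rangle.
$$

Write $w=f+e\cdot x$ with $f\in X$. We have $A\Psi_1=i\partial_t\Psi_1+(C_0-L)\Psi_1$, and $(C_0-L)\Psi_1$ is bounded in $H^1$. So (3) gives
$$
|\langle A\Psi_1,\hat f\phi\rangle|\le C(1+\|\partial_t\Psi_1\|_*)\|f\|_X\|\phi\|_{H^1}.
$$
For the linear part, use the quadratic form of $A$ and put the weight on $\Psi_1$:
$$
|\langle A\Psi_1,\widehat{e\cdot x}\,\phi\rangle|\le C|e|\,\|\langle\mathbf x\rangle\Psi_1\|_{H^1}\|\phi\|_{H^1}.
$$
Take $\kappa=C(1+\|\partial_t\Psi_1\|_*)$ and apply Lemma 4. ∎

**Lemma 6 (force balance).** At every time, and for all real $f\in C_c^\infty(\mathbb R^3)$,
$$
\int w\operatorname{div}(\rho\nabla f)=\int\big(F:\nabla^2f+G\cdot\nabla f\big),\tag{7}
$$
where $F,G$ do not depend on $f$ and $\|F\|_{3/2}+\|G\|_{3/2}\le C\|\phi\|_{H^1}$.

*Proof.* Let $P=-i(2\nabla f(x_1)\cdot\nabla_1+\Delta f(x_1))$, a symmetric operator. For either solution, $\frac d{dt}\int f\rho=N\langle\Psi,P\Psi\rangle$. Since $\Psi\in C_tH^2\cap C_t^1L^2$, we may differentiate again:
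$$
\frac{d^2}{dt^2}\int f\rho=2N\operatorname{Im}\langle P\Psi,H_v\Psi\rangle
=\int\Big(4\tau:\nabla^2f-\rho\Delta^2f+2v\operatorname{div}(\rho\nabla f)+2g\cdot\nabla f\Big).
$$
Here
$$
\tau_{\alpha\beta}(x)=N\operatorname{Re}\langle\partial_\alpha\Psi(x),\partial_\beta\Psi(x)\rangle_{\mathfrak h},\qquad
g(x)=\lambda N(N-1)\Big\langle\Psi(x),\frac{x-x_2}{|x-x_2|^3}\Psi(x)\Big\rangle_{\mathfrak h}.
$$
The second equality follows by integration by parts when $\Psi\in C_c^\infty$. It extends to $\Sigma$ by continuity, using Hardy's inequality for $g$.

Subtracting the identities for the two solutions gives (7) with $F=2(\tau_1-\tau_2)$ and $G=g_1-g_2$. Put $\Theta=\Psi_1+\Psi_2$. By Cauchy–Schwarz and Hardy's inequality in $x_2$,
$$
|F(x)|\le C\|\nabla_1\phi(x)\|_{\mathfrak h}\|\nabla_1\Theta(x)\|_{\mathfrak h},\qquad
|G(x)|\le C\|\nabla_2\phi(x)\|_{\mathfrak h}\|\nabla_2\Theta(x)\|_{\mathfrak h}.
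$$
In each product the first factor has $L^2$ norm at most $\|\phi\|_{H^1}$. The second has $L^6$ norm at most $C\|\Theta\|_{H^2}$. ∎

## 5. The degenerate elliptic equation

In this section $\rho$ is the density of a fixed nonzero element of $\Sigma$, and $\Omega=\{\rho>0\}$. This set is open and nonempty. We study the equation
$$
\int z\operatorname{div}(\rho\nabla f)=0\quad\text{for all }f\in C_c^\infty(\Omega).\tag{8}
$$
We use the standard interior estimate for the Laplacian: if $1<r<\infty$ and $\Delta y=\operatorname{div}J$ with $y,J\in L^r_{\rm loc}$, then $y\in W^{1,r}_{\rm loc}$, with the corresponding local bounds.

**Lemma 7 (compactness).** Let $\rho_n\to\rho$ in $W^{1,6}$, let $z_n$ be bounded in $Y$, and let $F_n,G_n\to0$ in $L^{3/2}$. Suppose (7) holds with $(z_n,\rho_n,F_n,G_n)$ in place of $(w,\rho,F,G)$. Then a subsequence of $z_n$ converges in $L^{3/2}_{\rm loc}(\Omega)$, and the limit satisfies (8).

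*Proof.* Put $q_n=\sum_{\alpha,\beta}\Delta^{-1}\partial_\alpha\partial_\beta F_{n,\alpha\beta}$. The Riesz transforms are bounded, so $q_n\to0$ in $L^{3/2}$. The equation reads
$$
\Delta(\rho_nz_n-q_n)=\operatorname{div}(z_n\nabla\rho_n-G_n).
$$
Since $z_n$ is bounded in $L^{4/3}_{\rm loc}$, both parentheses are bounded in $L^{12/11}_{\rm loc}$. Thus $\rho_nz_n-q_n$ is bounded in $W^{1,12/11}_{\rm loc}$. The Sobolev exponent of this space is $12/7>3/2$, so $\rho_nz_n$ is precompact in $L^{3/2}_{\rm loc}$. Since $\rho_n\to\rho$ uniformly, we may divide by $\rho_n$ on compact subsets of $\Omega$ and pass to the limit in the equation. ∎

**Lemma 8 (Liouville theorem).** Let $z\in Y$ satisfy (8).

(i) Then $z\in H^1_{\rm loc}(\Omega)$.

(ii) If also $z\sqrt\rho\in L^2(\mathbb R^3)$, then $\nabla z=0$ in $\Omega$.

*Proof.* (i) In $\Omega$ we have $\Delta(\rho z)=\operatorname{div}(z\nabla\rho)$. Suppose $z\in L^p_{\rm loc}(\Omega)$ with $4/3\le p\le4$. Then $\rho z\in W^{1,r}_{\rm loc}(\Omega)$ with $1/r=1/p+1/6$, and Sobolev's inequality lowers $1/p$ by $1/6$. Starting from $p=4/3$, we reach $12/7$, $12/5$ and $4$. Then
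$$
\rho\nabla z=\nabla(\rho z)-z\nabla\rho\in L^{12/5}_{\rm loc}(\Omega).
$$
So $z\in H^1_{\rm loc}(\Omega)$, and $\operatorname{div}(\rho\nabla z)=0$ weakly in $\Omega$.

(ii) We cut off along level sets of the density. Choose a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\eta=\chi(\rho/\varepsilon)$ and $\gamma(s)=s\chi'(s)$. Since $\rho\to0$ at infinity, $\eta$ has compact support in $\Omega$. The field $\rho\nabla\eta=\gamma(\rho/\varepsilon)\nabla\rho$ lies in $H^1$. By (1),
$$
|\operatorname{div}(\rho\nabla\eta)|
=\Big|\gamma(\rho/\varepsilon)\Delta\rho+\gamma'(\rho/\varepsilon)\frac{|\nabla\rho|^2}{\varepsilon}\Big|
\le C\,\mathbf 1_{\{\varepsilon\le\rho\le2\varepsilon\}}(\sigma_0\sigma_2+\sigma_1^2).
$$
Test the equation with $\eta z/\langle z\rangle$ and integrate by parts once more:
$$
\int\eta\rho\,\frac{|\nabla z|^2}{\langle z\rangle^3}
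=\int\langle z\rangle\operatorname{div}(\rho\nabla\eta)
\le C\int_{\{\varepsilon\le\rho\le2\varepsilon\}}\langle z\rangle(\sigma_0\sigma_2+\sigma_1^2).
$$
The last integrand is in $L^1(\mathbb R^3)$. Indeed, $\langle z\rangle\sigma_0$ and $\sigma_2$ are in $L^2$. Also $\langle z\rangle\sigma_1^2\in L^1$, because $z\in Y$, $\sigma_1\in L^{6,2}$ and $\langle x\rangle\sigma_1\in L^2$.

As $\varepsilon\to0$, the right side tends to zero by dominated convergence, while $\eta\to1$ on $\Omega$. Fatou's lemma gives the claim. ∎

**Lemma 9 (rigidity).** Let $K\subset\Omega$ be compact and let $S$ be finite. Let $z\in L^1_{\rm loc}(\mathbb R^3)$ satisfy $\nabla z=0$ in $\Omega$. Then $z$ is constant in each of the following cases:

(i) $z$ is harmonic outside $K\cup S$;

(ii) $\Omega$ has full measure and $z$ is in $W^{1,1}_{\rm loc}$ outside $K\cup S$.

*Proof.* The open sets $\Omega$ and $\mathbb R^3\setminus(K\cup S)$ cover the connected set $\mathbb R^3\setminus S$. In case (i), $z$ is harmonic on this set and constant on a ball. In case (ii), $z$ is in $W^{1,1}_{\rm loc}$ on this set and its gradient vanishes almost everywhere. ∎

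For compact $K$, let $Y_K$ be the closed subspace of $Y$ consisting of functions harmonic outside $K$.

**Lemma 10 (exterior control).** Let $O\supset K$ be nonempty, bounded and open. Every $f\in Y_K$ satisfies $\|f\|_Y\le C\|f\|_{L^{3/2}(O)}$, and $f/\langle x\rangle$ is bounded outside $O$.

*Proof.* Choose $\zeta\in C_c^\infty(O)$ equal to $1$ near $K$, and put $g=\Delta((1-\zeta)f)$. It is supported in $\operatorname{supp}\nabla\zeta$. Interior estimates for harmonic functions give $\|g\|_\infty\le C\|f\|_{L^{3/2}(O)}$. Its Newton potential $\Delta^{-1}g$ obeys the same bound. Now
$$
f=\zeta f+\Delta^{-1}g+\ell,
$$
where $\ell\in Y$ is harmonic on $\mathbb R^3$. Harmonic functions in $X$ are bounded by the mean value property, so $\ell$ is affine. The identity gives $\|\ell\|_{L^{3/2}(O)}\le C\|f\|_{L^{3/2}(O)}$, and all norms on affine functions are equivalent. ∎

## 6. Proof of Theorem 1

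Suppose first that all Taylor coefficients $a_k$ lie in $Y_K$. For $f\in C_c^\infty(\mathbb R^3\setminus K)$, the analytic function $t\mapsto\int a(t)\Delta f$ then vanishes identically. So we can absorb $a$ into $b$ and take $a=0$.

It therefore suffices to study the following two situations, which we treat together.

* **Case I.** $a=0$, and $t_0\in[0,T)$ is any time with $\phi(t_0)=0$.
* **Case II.** $t_0=0$, $\rho(0,\cdot)>0$ almost everywhere, and there is a least $k\ge0$ with $a_k\notin Y_K$.

We will show that Case II is impossible, and that in Case I both $\phi$ and $w$ vanish on some interval $[t_0,t_0+\varepsilon]$. Put $\rho_0=\rho(t_0,\cdot)$ and $\Omega=\{\rho_0>0\}$. By (B), $K\subset\Omega$. When we apply Lemma 9, we use part (i) in Case I and part (ii) in Case II.

**Step 1: matching the nuclei.** Since $\phi(t_0)=0$, Lemma 6 shows that $w(t_0)$ satisfies (8). Also $w(t_0)\sqrt{\rho_0}\in L^2$. Apply Lemmas 8 and 9, taking for the finite set all nuclear positions at time $t_0$. They show that $w(t_0)$ is constant, so it is zero by (6).

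Outside $K$, the function $a(t_0)+b(t_0)$ is in $L^3_{\rm loc}$, whereas $|x|^{-1}$ is not. So at time $t_0$ the two systems have the same nuclei outside $K$, with the same charges $Z_m$. From now on $m$ indexes only these nuclei. Denote their paths in the two systems by $R_m^1(t)$ and $R_m^2(t)$. Put $R_m=R_m^1(t_0)=R_m^2(t_0)$ and $S=\{R_m\}$.

**Step 2: decomposing $w$.** Let $K'$ be a compact neighbourhood of $K$ contained in $\Omega\setminus S$, with $K'=\emptyset$ if $K=\emptyset$. In Case II choose it so small that $a_k\notin Y_{K'}$. This is possible because the support of $\Delta a_k$ is not contained in $K$. For $t$ near $t_0$, all nuclei that were in $K$ at time $t_0$ remain in $K'$.

Define
$$
w^{\rm nuc}(t)=\sum_mZ_m\Big(\frac1{|x-R_m^1(t)|}-\frac1{|x-R_m^2(t)|}\Big).
$$
In Case I put $\theta=0$ and $w^{\rm an}=0$, and omit all terms containing $a_k$ below. In Case II put $\theta(t)=t^k$ and
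$$
w^{\rm an}(t)=a(t)-\sum_{j<k}a_jt^j=\theta(t)\,(a_k+O(t))\quad\text{in }L^2+L^\infty.
$$
The remainder $w^{\rm har}=w-w^{\rm nuc}-w^{\rm an}$ lies in $Y_{K'}$. Set
$$
d(t)=\|w^{\rm har}(t)\|_Y+\sum_m|R_m^1(t)-R_m^2(t)|+\theta(t).
$$
By (4),
$$
\|w(t)\|_Y\le Cd(t).\tag{9}
$$

**Step 3: the state controls the potential.** We claim that, for some $C,\varepsilon>0$,
$$
d(t)\le C\|\phi(t)\|_{H^1}\qquad(t_0\le t\le t_0+\varepsilon).\tag{10}
$$
Otherwise there are times $t_n\ge t_0$ with $t_n\to t_0$ and $d_n:=d(t_n)>n\|\phi(t_n)\|_{H^1}$.

Put $z_n=w(t_n)/d_n$. By (9) and Lemmas 6 and 7, a subsequence converges in $L^{3/2}_{\rm loc}(\Omega)$ to a solution of (8) with density $\rho_0$. Along a further subsequence,
$$
\frac{R_m^1(t_n)-R_m^2(t_n)}{d_n}\to p_m\in\mathbb R^3,\qquad\frac{\theta(t_n)}{d_n}\to\theta_*\ge0.
$$
Then $w^{\rm an}(t_n)/d_n\to\theta_*a_k$ in $L^2+L^\infty$, and
$$
\frac{w^{\rm nuc}(t_n)}{d_n}\to z^{\rm nuc}:=\sum_mZ_m\frac{p_m\cdot(x-R_m)}{|x-R_m|^3}
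$$
locally uniformly outside $S$. This last sequence is bounded in $L^{4/3}_{\rm loc}$ by (4), so it also converges in $L^1_{\rm loc}(\mathbb R^3)$.

Choose a nonempty open set $O$ with $K'\subset O\Subset\Omega\setminus S$. By the preceding convergences, $w^{\rm har}(t_n)/d_n$ is Cauchy in $L^{3/2}(O)$. By Lemma 10 it converges in $Y$ to some $z^{\rm har}\in Y_{K'}$. Consequently
$$
\|z^{\rm har}\|_Y+\sum_m|p_m|+\theta_*=1.\tag{11}
$$
The function $z=z^{\rm har}+z^{\rm nuc}+\theta_*a_k\in Y$ is the limit of $z_n$ in $L^1_{\rm loc}(\mathbb R^3)$. It satisfies (6) and (8).

We check that $z\sqrt{\rho_0}\in L^2$. By Lemma 8(i), $z$ is square integrable on $O$ and on small balls around those $R_m$ that lie in $\Omega$. On the rest of $\mathbb R^3$ we treat the terms separately:

* $|z^{\rm har}|\le C\langle x\rangle$ by Lemma 10, and $\langle x\rangle\sqrt{\rho_0}\in L^2$.
* $a_k\in L^2+L^\infty$, and $\sqrt{\rho_0}\in L^\infty\cap L^2$.
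* The dipoles centred at points $R_m\in\Omega$ are bounded there.
* The dipoles centred at points $R_m\notin\Omega$ are controlled by (2).

Lemmas 8(ii) and 9 now show that $z$ is constant, and (6) gives $z=0$.

Near $R_m$, the function $z^{\rm har}+\theta_*a_k$ is square integrable, but a nonzero dipole is not. Hence every $p_m=0$, and so $\theta_*a_k=-z^{\rm har}\in Y_{K'}$. In Case II the choice of $K'$ forces $\theta_*=0$. In Case I, $\theta_*=0$ by definition. Thus $z^{\rm har}=0$ as well, contradicting (11). This proves (10).

**Step 4: conclusion.** Lemma 5, (9) and (10) give
$$
\mathcal E'\le C(1+\kappa)\mathcal E\quad\text{a.e. on }[t_0,t_0+\varepsilon],\qquad\mathcal E(t_0)=0.
$$
By Grönwall's lemma, $\phi=0$ on this interval. Then $d=0$ and $w=0$ there.

In Case II this contradicts $d(t)\ge t^k$. So we may take $a=0$. Let
$$
t_*=\sup\{t<T:\phi=0\text{ on }[0,t]\}.
$$
If $t_*<T$, then $\phi(t_*)=0$ by continuity, and Case I at $t_0=t_*$ gives a contradiction. So $\phi=0$ on $[0,T)$. Step 1 then gives $w(t)=0$ for every $t$. ∎

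**Remark.** The exclusion of Case II used only Taylor's formula. Suppose $K=\emptyset$ and (A) holds with $a$ merely $C^\infty$ in time. The proof then shows that every $a_k$ is constant. So in special case 1 it suffices that $a$ be smooth with values in $L^2+L^\infty$ and analytic in $t$ for each fixed $x$, the form of analyticity used in [FLLS].

## 7. Proof of Theorem 3

The map $t\mapsto H(t):=H_{v_1}(t)$ is $C^1$ into the bounded operators from $H^2$ to $L^2$. Hence the solution $\Psi_1$ lies in $C_tH^2\cap C^1_tL^2$ by Kato's theorem [K].

We first replace Lemma 4 by the bound $\partial_t\Psi_1\in L^\infty_{\rm loc}([0,T);H^1)$. For $t<0$, set $v_1(t)=v_1(0)$ and $\Psi_1(t)=e^{-itH(0)}\Psi_0$. Then $\Phi=D_h\Psi_1$ solves
$$
i\partial_t\Phi=H\Phi+g,\qquad g=\widehat{D_hv_1}\,\Psi_1(\cdot+h).
$$
On compact intervals, uniformly in small $h$, both $\Phi$ and $g$ are bounded in $L^2$, and $\partial_tg$ is bounded in $L^1_tH^{-1}$. For the last bound, note that $\partial_tv_1$ has locally bounded variation in $L^3$, and that $\hat f$ maps $L^2$ to $H^{-1}$ when $f\in L^3$.

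Since $\operatorname{Re}\langle H\Phi+g,\partial_t\Phi\rangle=0$,
$$
\frac d{dt}\big(\langle\Phi,H\Phi\rangle+2\operatorname{Re}\langle g,\Phi\rangle\big)
=\langle\Phi,\widehat{\partial_tv_1}\Phi\rangle+2\operatorname{Re}\langle\partial_tg,\Phi\rangle.
$$
After adding a large constant, the differentiated quantity is comparable to $1+\|\Phi\|_{H^1}^2$. It is bounded at $t=-1$, uniformly in $h$, because $H(0)\Psi_0\in H^1$. Grönwall's lemma and the limit $h\to0$ give the required bound.

Normalize $w$ to have mean zero, and take $Y=L^{3/2}(\mathbb T^3)$. The proof of Lemma 5 now applies with $L=0$, the $H^1$ norm in place of $\|\cdot\|_*$, and bounded $\kappa$. It uses no time derivative of $v_2$. The proofs of Lemmas 6, 7 and 8(i) apply on the torus, with the inhomogeneous forms of Hardy's and Sobolev's inequalities.

We claim that $\|w\|_{3/2}\le C\|\phi\|_{H^1}$ on compact time intervals. Otherwise Lemma 7 gives times $t_n\to t_0$ for which $w(t_n)/\|w(t_n)\|_{3/2}$ converges in $L^{3/2}(\mathbb T^3)$. The limit $z$ has norm one and mean zero. By Lemma 8(i), it is an $H^1$ solution of $\operatorname{div}(\rho(t_0)\nabla z)=0$. Testing with $z$ gives $z=0$, a contradiction.

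Lemma 5 and Grönwall's lemma now give $\phi=0$, and hence $w=0$. ∎

## 8. Proof of Proposition 2

For $q=(t,x)$ define $\Gamma_q:\Sigma\to\mathfrak h$ by $\Gamma_q\Psi_0=\Psi(t,x)$. By the closed graph theorem, the solution map is bounded from $\Sigma$ to $C_t\Sigma\cap C_t^1\mathcal H$ on compact intervals. We also have
$$
\sup_x\|\Phi(x)\|_{\mathfrak h}\le C\|\Phi\|^{1/4}\|\Phi\|_{H^2}^{3/4},\qquad H^2(\mathbb R^3;\mathfrak h)\subset C^{0,1/2}.
$$
So $q\mapsto\Gamma_q$ is locally Hölder continuous of exponent $1/4$ in operator norm.

Fix $q_0$. The propagator maps $\Sigma$ onto $\Sigma$, and $N\ge2$, so $\Gamma_{q_0}$ has infinite rank. Choose a subspace $D\subset\Sigma$ of complex dimension $9$ on which it is injective. Let $\pi$ be the orthogonal projection onto $\Gamma_{q_0}D$. Then $\pi\Gamma_q|_D$ is invertible for $q$ in a compact neighbourhood $Q$ of $q_0$.

The set of initial states whose density is positive on $Q$ is open. To see that it is dense, fix $\Psi_0$. If $f\in D$ and $\Gamma_q(\Psi_0+f)=0$ for some $q\in Q$, then
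$$
f=-(\pi\Gamma_q|_D)^{-1}\pi\Gamma_q\Psi_0.
$$
Such $f$ lie in a $1/4$-Hölder image of $Q\subset\mathbb R^4$, which has Hausdorff dimension at most $16$. Since $D$ has real dimension $18$, there are arbitrarily small $f\in D$ outside this image.

Countably many such sets $Q$ cover $[0,T)\times\mathbb R^3$, and Baire's theorem finishes the proof. ∎
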